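\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\RN}{\mathbb R^n}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Cc}{\mathcal C}
\newcommand{\m}{\mathfrak m}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ri}{\operatorname{ri}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\sat}{\operatorname{sat}}
\newcommand{\bx}{\hfill$\Box$\medskip}

\title{The Whitney extension problem for $C^\infty$\\ and smooth selections of set-valued mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
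\maketitle

\begin{abstract}
We characterize the restrictions of $C^\infty(\RN)$ to an arbitrary subset of $\RN$. The criterion uses a Glaeser-type refinement of sets of formal power series, iterated transfinitely. For $n\ge2$, a function has a $C^\infty$ extension if and only if none of these sets is empty after $\omega^{n-1}$ refinements, and no smaller ordinal has this property. More generally, we decide when a mapping from $\RN$ to the convex subsets of $\R^d$ has a $C^\infty$ selection. The exact number of refinements for this problem is $\omega^{n-1}\cdot d$.
\end{abstract}

\section{The main problem and main results}

For $0\le k\le\infty$ we write $C^k(\RN,\R^d)$ for the space of $k$ times continuously differentiable mappings, with the topology of locally uniform convergence of derivatives. No bounds at infinity are imposed. The letter $\omega$ always denotes the first infinite ordinal.

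\medskip
{\bf Problem.} Let $E\subset\RN$ and $f:E\to\R$ be arbitrary. How can one recognize, from the values of $f$, whether $f=F|_E$ for some $F\in C^\infty(\RN)$?
\medskip

For a finite order of smoothness this is the question of Whitney \cite{W1,W2}. It was answered by Whitney for $C^k(\R)$ and by Glaeser \cite{G} for $C^1(\RN)$. Brudnyi and Shvartsman approached it through finiteness principles, see \cite{BS}, and Bierstone, Milman and Paw{\l}ucki \cite{BMP2} through iterated limits of jets. The general case was settled by C.~Fefferman \cite{F1,F2}. His solution uses the {\it Glaeser refinement}, which removes a candidate for the $k$-jet at a point if it is incompatible with the candidates at nearby points.

\begin{theorem}[\cite{F2}]\label{Fef}
Let $E$ be compact and $k<\infty$. Attach to each $x\in E$ the set of $k$-jets with value $f(x)$. Then $f$ has a $C^k$ extension if and only if all these sets remain non-empty after $2\binom{n+k}{k}+1$ Glaeser refinements.
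\end{theorem}

The number of points compared in one refinement was studied in \cite{BM2}, and the number of refinements needed for $k=1$ in \cite{KZ}. Shvartsman \cite{S} treated Whitney problems as selection problems for mappings whose values are convex sets of jets, and suggested that a finiteness principle should hold for such mappings under mild conditions. A principle of this kind was proved by Fefferman, Israel and Luli \cite{FIL}. Theorem \ref{Fef} has been extended to linear systems in \cite{FL} and to convex constraints by Jiang, Luli and O'Neill \cite{JLO2}.

These results do not decide the case $k=\infty$, for the following reason.

\begin{theorem}[Merrien \cite{Me}, Paw{\l}ucki \cite{P}]\label{MP}
A function on a closed subset of $\R$ which has a $C^k$ extension for every finite $k$ has a $C^\infty$ extension. For closed subsets of $\RN$, $n\ge2$, this is false.
\end{theorem}

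The subanalytic sets for which the implication holds are described in \cite{BMP1,BM1}. We know of no earlier criterion for arbitrary sets when $n\ge2$.

To state our criterion, let $\Rc:=\R[[t_1,\dots,t_n]]$ and $\Fc:=\Rc^d$. Let $\Pc_k\subset\Fc$ be the space of $\R^d$-valued polynomials of degree at most $k$, and let $\pi_k:\Fc\to\Pc_k$ be the truncation. The Taylor series of $F$ at $x$ is
$$
T_xF:=\sum_\nu \frac{1}{\nu!}D^\nu F(x)\,t^\nu\in\Fc ,
$$
and $T^k_xF\in\Pc_k$ is the sum of the terms with $|\nu|\le k$. For a finite set $S\subset\RN$ and a family $P_y\in\Fc$, $y\in S$, we consider the Whitney seminorm
$$
W_k(\{P_y\}):=\max_{y,z\in S,\ y\ne z}\ \max_{|\nu|\le k}\
\frac{|(D^\nu\pi_kP_y)(0)-(D^\nu\pi_kP_z)(y-z)|}{|y-z|^{k+1-|\nu|}} .
$$

Let $G$ assign to each $x\in\RN$ a possibly empty set $G(x)\subset\Fc$. Its {\it refinement} $G'$ is defined as follows. A series $P\in G(x)$ belongs to $G'(x)$ if for every $k\ge1$ there are $M,\delta>0$ with this property:
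\begin{quote}
for every set $S\subset B(x,\delta)$ consisting of $x$ and at most $k$ other points, there are $P_y\in G(y)$, $y\in S$, such that $P_x=P$ and $W_k(\{P_y\})\le M$.
\end{quote}
We put $G^0:=G$, $G^{\alpha+1}:=(G^\alpha)'$, and $G^\alpha(x):=\bigcap_{\beta<\alpha}G^\beta(x)$ if $\alpha$ is a limit ordinal.

Given $f:E\to\R$, we take $d=1$ and let $G_f(x):=\{P\in\Rc:P(0)=f(x)\}$ for $x\in E$ and $G_f(x):=\Rc$ for $x\notin E$.

\begin{theorem}\label{WH}
Let $n\ge2$ and $E\subset\RN$. A function $f:E\to\R$ extends to a $C^\infty$ function on $\RN$ if and only if
$$
G_f^{\,\omega^{n-1}}(x)\ne\emptyset\quad\text{for all } x\in\RN .
$$
The statement becomes false if $\omega^{n-1}$ is replaced by any smaller ordinal.
\end{theorem}

Theorem \ref{WH} is a case of a selection theorem. We call $A\subset\Fc$ {\it $\Rc$-convex} if
$$
\vf P+(1-\vf)Q\in A\quad\text{whenever } P,Q\in A,\ \vf\in\Rc,\ 0<\vf(0)<1 .
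$$
A {\it bundle} is a mapping $G$ on $\RN$ all of whose values are $\Rc$-convex. A {\it smooth selection} of $G$ is a mapping $F\in C^\infty(\RN,\R^d)$ such that $T_xF\in G(x)$ for all $x$. Put
$$
\lambda:=\omega^{n-1}\cdot d\quad\text{if } n\ge2,\qquad \lambda:=3d+1\quad\text{if } n=1 .
$$
Our main result is the following.

\begin{theorem}\label{MAIN}
A bundle $G$ has a smooth selection if and only if $G^\lambda(x)\neq\emptyset$ for all $x\in\RN$. In this case, for every $x$,
$$
G^\lambda(x)=\{T_xF:\ F\text{ is a smooth selection of } G\}.
$$
\end{theorem}

The sets $G(x)$ need not be closed, and nothing is assumed about their dependence on $x$. For example, any family of convex sets $K(x)\subset\R^d$ defines a bundle
$$
G_K(x):=\{P\in\Fc:\ P(0)\in K(x)\}.
$$
Thus the theorem decides whether there is a $C^\infty$ mapping with $F(x)\in K(x)$ for all $x$. This includes the existence of non-negative $C^\infty$ extensions, and the $C^\infty$ solvability of systems of equations $\sum_j a_{ij}(x)F_j(x)=b_i(x)$, or of the corresponding inequalities, with arbitrary functions $a_{ij},b_i$. Cosets of submodules of $\Fc$ are also $\Rc$-convex.

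\begin{remark}{\em
Ordinary convexity of the values is not enough. Let $n=d=1$, $G(0)=\{0\}$, $G(1)=\{1\}$, and let $G(x)$ be the set of constant series for all other $x$. Then $G'=G$, but there is no smooth selection.}
\end{remark}

The ordinal $\lambda$ is optimal already for a single linear equation.

\begin{theorem}\label{SHARP}
Let $n\ge2$ and $d\ge1$. There is a compact set $E\subset\RN$ with the following property. For every $\alpha<\omega^{n-1}\cdot d$ there are affine hyperplanes $K(x)\subset\R^d$, $x\in E$, such that, with $K(x):=\R^d$ off $E$, all the sets $G_K^\alpha(x)$ are non-empty and $G_K$ has no smooth selection.
\end{theorem}

A hyperplane in $\R$ is a point, so Theorem \ref{WH} follows from Theorems \ref{MAIN} and \ref{SHARP}.

In Section 2 we express the refinement in terms of local selections of finite smoothness. This is the only place where the finiteness principle of \cite{FIL} is used. In Section 3 we construct smooth selections of bundles satisfying $G'=G$. It then remains to bound the number of refinements. For $k$-jets this is done, following Glaeser, by induction on the dimension of the values. Our values are in general infinite-dimensional. In Section 4 we replace dimension by an ordinal rank, built from the Hilbert--Samuel function of a saturated submodule of $\Fc$. It is the passage to saturations that gives the exponent $n-1$ rather than $n$. Theorem \ref{MAIN} is proved in Section 5 and Theorem \ref{SHARP} in Section 6.

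\section{$\Rc$-convex sets and sections of finite smoothness}

Let $\m$ be the maximal ideal of the Noetherian local ring $\Rc$, and let $I\subset\Fc$ be a submodule. By Krull's intersection theorem,
\begin{equation}\label{Krull}
P\in I\quad\text{if and only if}\quad \pi_kP\in\pi_kI\ \text{ for all } k .
\end{equation}
By the Artin--Rees lemma there is an integer $q$ such that $I\cap\m^{q+1}\Fc\subset\m I$. We call any such $q$ an {\it Artin--Rees number} of $I$.

For a non-empty convex set $A\subset\Fc$ let
$$
I(A):=\{c(P-Q):\ c\ge0,\ P,Q\in A\}.
$$
This is the linear span of $A-A$, so $\aff A=P+I(A)$ for each $P\in A$. The symbol $\ri$ denotes the relative interior of a finite-dimensional convex set. Recall that such a set and its closure have the same relative interior.

\begin{lemma}\label{conv}
Let $A\ne\emptyset$ be $\Rc$-convex.

(i). If $p_1,\dots,p_s\in\overline{\pi_kA}$, $\vf_i\in\Rc$, $\vf_i(0)\ge0$ and $\sum\vf_i\equiv1$ modulo $\m^{k+1}$, then $\pi_k(\sum\vf_ip_i)\in\overline{\pi_kA}$.

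(ii). $I(A)$ is a submodule of $\Fc$.

(iii). Let $q$ be an Artin--Rees number of $I(A)$. If $Q\in\aff A$ and $\pi_qQ\in\ri\pi_qA$, then $Q\in A$.
\end{lemma}

{\it Proof.} A series with non-zero constant term is invertible, so induction on the number of terms gives
\begin{equation}\label{comb}
\sum\vf_iP_i\in A\quad\text{if } P_i\in A,\ \ \vf_i(0)>0,\ \ \sum\vf_i=1 .
\end{equation}
In (i) we may assume that $\sum\vf_i=1$. Replace $\vf_i$ by $(1-\ve)\vf_i+\ve/s$, approximate $p_i$ by elements of $\pi_kA$, apply \eqref{comb} and pass to the limit.

Let $P,Q\in A$ and $\vf\in\Rc$. For small $\ve>0$ the set $A$ contains both $(\frac12+\ve\vf)P+(\frac12-\ve\vf)Q$ and $\frac12(P+Q)$. Their difference is $\ve\vf(P-Q)$, which proves (ii).

For (iii), choose $P_0,\dots,P_s\in A$ such that the differences $P_i-P_0$ generate $I(A)$, and let $\bar P$ be the average of $P_0,\dots,P_s$. Since $\pi_qQ\in\ri\pi_qA$, there are $P_{s+1}\in A$ and $\tau\in(0,1)$ such that $\pi_qQ=\pi_q(\tau\bar P+(1-\tau)P_{s+1})$. Then $Q-\tau\bar P-(1-\tau)P_{s+1}$ lies in $I(A)\cap\m^{q+1}\Fc\subset\m I(A)$. Hence
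$$
Q=\tau\bar P+(1-\tau)P_{s+1}+\sum_{i=1}^s\psi_i(P_i-P_0),\qquad\psi_i\in\m .
$$
This is a combination of $P_0,\dots,P_{s+1}$ of the form \eqref{comb}.\bx

A {\it $k$-section} of a bundle $G$ on an open set $U$ is a mapping $F\in C^k(U,\R^d)$ such that
$$
T^k_yF\in\overline{\pi_kG(y)}\quad\text{for all } y\in U .
$$
It {\it passes through $P$ at $x$} if $x\in U$ and $T^k_xF=\pi_kP$. Every $(k+1)$-section is a $k$-section. By Lemma \ref{conv}(i), patching $k$-sections by a non-negative smooth partition of unity gives a $k$-section.

We need the finiteness principle for shape fields, proved in \cite{FIL} for $d=1$ and extended to all $d$ in \cite[Section 2.3]{JLO1}. We state only the case of a shape field which does not depend on the size parameter.

\begin{theorem}[\cite{FIL,JLO1}]\label{FP}
There are constants $N,C$, depending only on $k,n,d$, with the following property. Let $E$ be a non-empty finite subset of a cube $\Delta$ of side at most $1$. For $y\in E$ let $\Gamma(y)\subset\Pc_k$ be a convex set such that $\pi_k(\vf_1^2p_1+\vf_2^2p_2)\in\Gamma(y)$ whenever $p_1,p_2\in\Gamma(y)$ and $\vf_1^2+\vf_2^2\equiv1$ modulo $\m^{k+1}$. Assume that for every $S\subset E$ with at most $N$ points there are $p_y\in\Gamma(y)$, $y\in S$, with $W_k(\{p_y\})\le M$. Then there is $F\in C^{k+1}(\Delta,\R^d)$ such that $T^k_yF\in\Gamma(y)$ for $y\in E$ and $|D^\nu F|\le CM$ on $\Delta$ for $|\nu|=k+1$.
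\end{theorem}

\begin{proposition}\label{loc}
Let $G$ be a bundle and $P\in G(x)$. Then $P\in G'(x)$ if and only if for every $k$ some $k$-section of $G$, defined near $x$, passes through $P$ at $x$.
\end{proposition}

{\it Proof. (Sufficiency.)} Let $F$ be a $(k+1)$-section through $P$. By Taylor's formula, $W_k(\{T^k_yF\})$ is bounded uniformly over the finite subsets $S$ of a small ball about $x$. For a fixed $S$ we can move the polynomials $T^k_yF$, $y\ne x$, into $\pi_kG(y)$ while increasing $W_k$ by at most $1$.

{\it (Necessity.)} Fix $k$, take $N$ from Theorem \ref{FP}, and apply the definition of $G'$ with the order $m:=\max\{k,N\}$. We may assume that $\delta\le1$. Consider a family with $P_x=P$ and $W_m(\{P_y\})\le M$. Comparing $P_y$ with $P_x$, we see that the coefficients of $\pi_mP_y$ are bounded independently of $S$. Therefore
$$
|D^\nu(\pi_mP_z-\pi_kP_z)(y-z)|\le C_1|y-z|^{k+1-|\nu|},\qquad|\nu|\le k,
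$$
and so $W_k(\{P_y\})\le M_1$, where $C_1$ and $M_1$ do not depend on $S$.

Let $\Delta\subset B(x,\delta)$ be a small closed cube centered at $x$. Put $\Gamma(x):=\{\pi_kP\}$ and $\Gamma(y):=\overline{\pi_kG(y)}$ for $y\ne x$. By Lemma \ref{conv}(i), Theorem \ref{FP} applies to every finite set $E\ni x$ in the interior of $\Delta$. The resulting mappings $F_E$ have the same $k$-jet at $x$ and uniformly bounded derivatives of order $k+1$. Hence they lie in one compact subset of $C^k(\Delta,\R^d)$. Each condition $T^k_yF\in\Gamma(y)$ defines a closed subset of this compact set, and any finitely many of these subsets intersect. A common point of all of them is the required section.\bx

Proposition \ref{loc} and Lemma \ref{conv}(i) show that $G'$ is again a bundle. By transfinite induction all the $G^\alpha$ are bundles, and
\begin{equation}\label{nec}
\text{every smooth selection of } G \text{ is a smooth selection of } G^\alpha .
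\end{equation}
The refinement is a local operation. In particular, if $G'=G$ on an open set, then $G^\alpha=G$ on this set for all $\alpha$.

\section{Smooth selections of stable bundles}

We call a bundle {\it stable} if all its values are non-empty and $G'=G$.

\begin{theorem}\label{STAB}
Let $G$ be a stable bundle, $x_0\in\RN$ and $P\in G(x_0)$. Then $G$ has a smooth selection $F$ with $T_{x_0}F=P$.
\end{theorem}

The proof uses two lemmas. The first plays the role of Whitney's spectral theorem \cite{W3}. It loses one derivative, which is harmless here, and in return requires no linear structure.

\begin{lemma}\label{patch}
Let $F\in C^{k+1}(\RN,\R^d)$. Suppose that for every $x$ we are given a $C^{k+1}$ mapping $F_x$ on a neighborhood $U_x$ of $x$ such that $T^{k+1}_xF_x=T^{k+1}_xF$. Then for every $\ve>0$ there are points $x_i$ and a locally finite smooth partition of unity $\vf_i\ge0$, $\operatorname{supp}\vf_i\subset U_{x_i}$, such that
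$$
\Big|D^\nu\Big(F-\sum_i\vf_iF_{x_i}\Big)\Big|\le C(k,n)\,\ve\quad\text{on }\RN,\qquad|\nu|\le k .
$$
\end{lemma}

{\it Proof.} For each $x$ choose an open ball $B_x\subset U_x$ centered at $x$ on which
$$
|D^\nu(F-F_x)(y)|\le\ve|y-x|^{k+1-|\nu|},\qquad|\nu|\le k .
$$
Call a closed dyadic cube $\Delta$ of side $\ell_\Delta\le1$ good if $2\Delta\subset B_{x_\Delta}$ for some $x_\Delta\in\Delta$. Every dyadic unit cube is a finite union of good cubes. Indeed, otherwise repeated bisection gives a nested sequence of cubes none of which is good, whereas all small cubes containing their common point are good.

We obtain a covering of $\RN$ by distinct good cubes whose doubles form a locally finite family. Order it linearly so that larger cubes precede smaller ones. Choose smooth functions $0\le\psi_\Delta\le1$, equal to $1$ on $\Delta$ and supported in $2\Delta$, with $|D^\nu\psi_\Delta|\le C\ell_\Delta^{-|\nu|}$ for $|\nu|\le k$. The functions
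$$
\vf_\Delta:=\psi_\Delta\prod_{\Delta'\prec\Delta}(1-\psi_{\Delta'})
$$
form a partition of unity. A point belongs to at most $C(n)$ doubled cubes of any given size. Summing a geometric series, we get $\sum_{\Delta'\preceq\Delta}|D^\nu\psi_{\Delta'}|\le C\ell_\Delta^{-|\nu|}$ for $0<|\nu|\le k$. Leibniz' rule now gives $|D^\nu\vf_\Delta|\le C\ell_\Delta^{-|\nu|}$. Hence, for $|\nu|\le k$,
$$
\Big|D^\nu\sum_\Delta\vf_\Delta(F-F_{x_\Delta})(y)\Big|
\le C\ve\sum_{\Delta:\,y\in2\Delta}\ell_\Delta^{\,k+1-|\nu|}\le C\ve\sum_{j\ge0}2^{-j},
$$
as required.\bx

The second lemma is a device of Michael \cite{Mi}.

\begin{lemma}\label{generic}
A non-empty closed convex subset $X$ of a separable Fr\'echet space contains a point $F$ such that $LF\in\ri L(X)$ for every continuous linear mapping $L$ into a finite-dimensional space.
\end{lemma}

{\it Proof.} Let $\{F_i\}$ be dense in $X$. Choose $c_i>0$ with $\sum c_i=1$, decreasing so fast that $F:=\sum c_iF_i$ converges. Then $F\in X$. If a continuous linear functional attains its maximum over $X$ at $F$, it attains it at every $F_i$, and so it is constant on $X$. Thus $L(X)$ has no proper supporting hyperplane at $LF$.\bx

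{\it Proof of Theorem \ref{STAB}.} By the definition of the refinement, $G$ remains stable if $G(x_0)$ is replaced by $\{P\}$. It is therefore enough to show that every stable bundle has a smooth selection.

Let $X_k$ be the set of $k$-sections of $G$ on $\RN$. It is closed and convex in $C^k(\RN,\R^d)$. Patching the local sections given by Proposition \ref{loc}, we see that
\begin{equation}\label{jets}
\pi_kG(x)\subset T^k_x(X_k)\subset\overline{\pi_kG(x)},\qquad x\in\RN .
\end{equation}

We claim that every $F\in X_{k+1}$ is a limit in $C^k$ of elements of $X_{k+2}$. By \eqref{jets} and Lemma \ref{generic} there is $F^\circ\in X_{k+1}$ with $T_x^{k+1}F^\circ\in\ri\pi_{k+1}G(x)$ for all $x$. The sections $(1-\tau)F+\tau F^\circ$, $0<\tau<1$, have the same property and tend to $F$ as $\tau\to0$. So we may assume that $T^{k+1}_xF=\pi_{k+1}P_x$ with $P_x\in G(x)$ for every $x$. Since $G$ is stable, some local $(k+2)$-section $F_x$ passes through $P_x$ at $x$. The claim now follows from Lemma \ref{patch}.

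Let $F_{k+1}\in X_{k+1}$ and $\ve,R>0$. By the claim we can successively choose $F_{j+1}\in X_{j+1}$, $j\ge k+1$, so that
$$
|D^\nu(F_{j+1}-F_j)|\le2^{-j}\ve\quad\text{on } B(0,R+j),\qquad|\nu|\le j-1 .
$$
The limit of this sequence belongs to $X_\infty:=\bigcap_jX_j$. Thus $X_{k+1}$ lies in the $C^k$-closure of $X_\infty$. By \eqref{jets}, the convex set $T^k_x(X_\infty)$ is dense in $\overline{\pi_kG(x)}$.

Finally, apply Lemma \ref{generic} to $X_\infty\subset C^\infty(\RN,\R^d)$. We obtain a smooth $F$ such that $T^k_xF\in\ri\pi_kG(x)$ for all $x$ and $k$. By \eqref{Krull}, $T_xF\in\aff G(x)$, and by Lemma \ref{conv}(iii), $T_xF\in G(x)$.\bx

\section{An ordinal rank for saturated modules}

The {\it Hilbert--Samuel function} and the {\it saturation} of a submodule $I\subset\Fc$ are
$$
h_I(k):=\dim(\Pc_k/\pi_kI),\qquad \sat I:=\{P\in\Fc:\ \m^jP\subset I\text{ for some } j\}.
$$
We set $h_I(-1):=0$. The module $I$ is {\it saturated} if $I=\sat I$; the module $\sat I$ is always saturated. Inequalities between Hilbert--Samuel functions are understood pointwise. If $J\subset I$, then $h_I\le h_J$, and by \eqref{Krull} equality holds only if $I=J$.

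\begin{proposition}\label{RANK}
Saturated submodules with the same Hilbert--Samuel function have a common Artin--Rees number. Moreover, one can assign an ordinal $r(I)$ to every saturated submodule $I\subset\Fc$ in such a way that:

(i). If $h_I\le h_J$, then $r(I)\le r(J)$, with equality only if $h_I=h_J$.

(ii). If $n\ge2$, then for every $k$ there is $\beta<\lambda$ such that $r(I)\ge\beta$ implies $\pi_kI=0$.

(iii). If $n=1$, then $r(I)\ge d$ implies $I=0$.
\end{proposition}

The ingredients are known. Ordinal heights of monomial ideals were related to Hilbert--Samuel polynomials by Aschenbrenner and Pong \cite{AP}, and Lemma \ref{fin} below is close to results of Trivedi \cite{T}. Hilbert--Samuel functions and initial monomials are also basic tools in the study of smooth functions on subanalytic sets \cite{BM1}. We recall three facts.

\medskip
{\it Initial modules.} Let $e_0,\dots,e_{d-1}$ be the standard basis of $\R^d$. Order the monomials $t^\nu e_i$ by the lexicographic order of the triples $(|\nu|,i,\nu)$. The least monomials of the non-zero elements of $I$ span a module
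$$
\ini I=N_0e_0\oplus\dots\oplus N_{d-1}e_{d-1},
$$
where the $N_i\subset\R[t]$ are monomial ideals. The number of monomials of degree at most $k$ outside $\ini I$ is $h_I(k)$. In particular, $h_I(k)-h_I(k-1)$ agrees for large $k$ with a polynomial $p_I(k)$.

If $\ini I$ is generated in degrees at most $q$, then $q$ is an Artin--Rees number of $I$. Indeed, choose $g_i\in I$ whose least monomials are these generators. Given $P\in I\cap\m^{q+1}\Fc$, cancel its least monomials one after another by monomial multiples of the $g_i$. This gives $P=\sum\psi_ig_i$ with $\psi_i\in\m$.

\medskip
{\it Maclagan's theorem} (\cite{Ma}, see also \cite[Section 1]{AP}). Every infinite sequence of monomial ideals of $\R[t]$ has an infinite subsequence in which each ideal contains the next. Applying this $d$ times, we get the same statement for the modules $\ini I$.

\medskip
{\it The Macaulay--Gotzmann representation} (\cite[Sections 4.2, 4.3]{BH}). The Hilbert polynomial of a quotient of a polynomial ring by a homogeneous ideal has a unique representation
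\begin{equation}\label{Gotz}
p(k)=\sum_{i=1}^s\binom{k+a_i-i+1}{a_i},\qquad a_1\ge\dots\ge a_s\ge0,\quad s\ge0 .
\end{equation}
This applies to $p_I$. To see it, write the proper ideals among the $N_i$ in disjoint sets of variables, and factor out all of them together with all products of two variables from different sets. The quotient has Hilbert polynomial $p_I$.

\begin{lemma}\label{fin}
For every polynomial $p$, the saturated submodules $I$ with $p_I=p$ have only finitely many different initial modules.
\end{lemma}

{\it Proof.} Let $I\neq\Fc$ be saturated and $\Mc:=\Fc/I$. Then $\m$ is not an associated prime of $\Mc$. Choose a linear form $u$ outside the associated primes of $\Mc$, and outside those associated primes of the graded $\R[t]$-module $\bigoplus_j\m^j\Mc/\m^{j+1}\Mc$ which differ from $(t_1,\dots,t_n)$. This excludes only finitely many proper subspaces of linear forms. Multiplication by $u$ is injective on $\Mc$, and for some $c$ it is injective on $\m^j\Mc/\m^{j+1}\Mc$ for all $j\ge c$.

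If $k$ is large and $uv\in\m^{k+1}\Mc$, then $v\in\m^c\Mc$ by the Artin--Rees lemma, and hence $v\in\m^k\Mc$. So the first arrow in the exact sequence
$$
\Mc/\m^k\Mc\ \stackrel{u}{\longrightarrow}\ \Mc/\m^{k+1}\Mc\longrightarrow\Mc/(u\Mc+\m^{k+1}\Mc)\longrightarrow0
$$
is injective for large $k$. With $J:=I+u\Fc$ we obtain
\begin{equation}\label{sup}
h_I(k)-h_I(k-1)\le h_J(k)\quad\text{for all } k\ge0,\text{ with equality for large } k .
\end{equation}

Suppose that there are saturated modules $I_1,I_2,\ldots\ne\Fc$ with $p_{I_j}=p$ and with distinct initial modules. Let $J_j$ correspond to $I_j$ as above. By Maclagan's theorem we may assume that both $\ini I_j$ and $\ini J_j$ decrease. Each $h_{J_j}$ eventually equals $p$, so the nested modules $\ini J_j$ coincide. Thus $h_{J_j}=h$ does not depend on $j$. By \eqref{sup}, for large $k$ the difference
$$
\sum_{i=0}^kh(i)-h_{I_j}(k)
$$
is a non-negative integer $c_j$ independent of $k$. Since $\ini I_j$ decreases strictly, $c_1>c_2>\cdots$, which is impossible.\bx

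{\it Proof of Proposition \ref{RANK}.} The first assertion follows from Lemma \ref{fin}. If $n=1$ and $I$ is saturated, then $\Fc/I$ is free of some rank $j\le d$, and $h_I(k)=j(k+1)$. In this case we put $r(I):=j$.

Let $n\ge2$. For a submodule $I\ne0$ write $p_I$ in the form \eqref{Gotz} and set
$$
o(I):=\omega^{a_1}+\dots+\omega^{a_s}.
$$
Cancelling the common initial terms of two representations and comparing the degrees of the remainders, we see that $o(I)\le o(J)$ if and only if $p_I(k)\le p_J(k)$ for large $k$. The degree of $p_I$ is at most $n-1$. Since some $N_i$ is non-zero, the coefficient of $k^{n-1}/(n-1)!$ in $p_I$ is at most $d-1$. Hence $o(I)<\omega^{n-1}\cdot d=\lambda$.

Divide the Hilbert--Samuel functions of the non-zero saturated submodules into blocks according to the value of $o(I)$. By Lemma \ref{fin} each block is finite. Arrange the blocks in increasing order, and order each block linearly so as to extend the pointwise order. The result is a well-ordering which extends the pointwise order. Let $r(I)$ be the position of $h_I$ in it, and put $r(0):=\lambda$.

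By transfinite induction, an ordered sum of finite sets indexed by the ordinals $\le\gamma$ has order type less than $\gamma+\omega$. As $\lambda$ is a limit ordinal, $\gamma+\omega\le\lambda$ for all $\gamma<\lambda$. Thus $r(I)<\lambda$ for $I\ne0$, and (i) follows.

If $\pi_kI\ne0$, then $\ini I$ contains a monomial of degree $k$. Therefore $o(I)\le\gamma:=o(\Rc t_1^ke_0)$. So (ii) holds with $\beta$ equal to the order type of the union of the blocks with index at most $\gamma$.\bx

\section{Stabilization of the refinements}

The following theorem completes the proof of Theorem \ref{MAIN}.

\begin{theorem}\label{TERM}
If $G$ is a bundle and all the sets $G^\lambda(x)$ are non-empty, then $G^\lambda$ is stable.
\end{theorem}

The scheme of the argument goes back to Glaeser \cite{G}, see also \cite{BMP2,F2}. Relative interiors were used for convex sets of $k$-jets in \cite{JLO2}. We begin with a semicontinuity property which holds for all orders at once.

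\begin{lemma}\label{semi}
Let $G$ be a bundle, $G'(x)\ne\emptyset$ and $J:=\sat I(G'(x))$. Then $h_{I(G(y))}\le h_J$ for all $y\ne x$ in some neighborhood of $x$.
\end{lemma}

{\it Proof.} Note that $G(y)\ne\emptyset$ near $x$. Fix $k$ and $P\in J$. For some $j$ we have
$$
(t_1^2+\dots+t_n^2)^jP=c(P_1-P_2),\qquad c\ge0,\quad P_1,P_2\in G'(x).
$$
Let $F_1,F_2$ be $(k+2j)$-sections of $G$ passing through $P_1,P_2$ at $x$. Then
$$
c(F_1-F_2)(y)=|y-x|^{2j}\,(\pi_kP)(y-x)+R(y),
$$
where $D^\nu R(y)=o(|y-x|^{k+2j-|\nu|})$ for $|\nu|\le k$. For $y\ne x$ put $F(y):=c|y-x|^{-2j}(F_1-F_2)(y)$. By Leibniz' rule, $T^k_yF\to\pi_kP$ as $y\to x$. Since $I(G(y))$ is a module, $T^k_yF\in\pi_kI(G(y))$.

Let $\pi_kP$ run through a basis of $\pi_kJ$. Linear independence is an open condition, so
\begin{equation}\label{fixedk}
h_{I(G(y))}(k)\le h_J(k)
\end{equation}
in a punctured neighborhood of $x$ which may depend on $k$.

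If the lemma fails, there are points $y_i\to x$, $y_i\ne x$, at which the asserted inequality is false. By Maclagan's theorem we may assume that the functions $h_{I(G(y_i))}$ increase with $i$. An order $k$ at which the inequality fails for $y_1$ is then an order at which it fails for all $y_i$. This contradicts \eqref{fixedk}.\bx

The next lemma shows that the convex sets essentially stop changing once their affine hulls do.

\begin{lemma}\label{key}
Let $G$ be a bundle, $U$ an open set and $Z\subset U$. Suppose that $G^3=G$ on $U\setminus Z$. Suppose also that for $z\in Z$ we have $G^2(z)\ne\emptyset$ and $I(G^2(z))=I(G(z))$, and that these modules are saturated and have the same Hilbert--Samuel function for all $z\in Z$. Then
$$
\overline{\pi_kG^3(y)}=\overline{\pi_kG^2(y)}\quad\text{for all } y\in U\text{ and all } k .
$$
\end{lemma}

{\it Proof.} Only the points $y\in Z$ need attention. By Proposition \ref{RANK}, the modules $I(G(z))$, $z\in Z$, have a common Artin--Rees number $q$. For $z\in Z$ the sets $G(z)$, $G^1(z)$ and $G^2(z)$ have the same affine hull $A(z)$, and $s:=\dim\pi_qA(z)$ does not depend on $z$.

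Let $P\in G^2(y)$ and $\pi_qP\in\ri\pi_qG^2(y)$. Every element of $G^2(y)$ is a limit of such series along a segment, so it suffices to prove that $P\in G^3(y)$. Fix a norm on $\Pc_q$ and put
$$
H(z):=\{Q\in A(z):\ \|\pi_qQ-\pi_qP\|<\ve\},\qquad z\in Z .
$$
We shall find $\ve>0$ and an open neighborhood $V\subset U$ of $y$ such that
\begin{equation}\label{H}
H(z)\subset G^j(z)\quad\text{for all } z\in Z\cap V
\end{equation}
for $j=1,2,3$. Since $P\in H(y)$, this will prove the lemma.

Choose $P_0,\dots,P_s\in G^2(y)$ such that the $\pi_qP_i$ are the vertices of an $s$-dimensional simplex with $\pi_qP$ in its relative interior. Let $F_i$ be a $q$-section of $G^1$ passing through $P_i$ at $y$. For $z\in Z$ close to $y$, the points $T^q_zF_i\in\overline{\pi_qG^1(z)}$ are affinely independent, so their affine hull is $\pi_qA(z)$. Barycentric coordinates depend continuously on the point and on the vertices. Hence, if $V$ and $\ve$ are small, then for $z\in Z\cap V$ and $Q\in H(z)$ all barycentric coordinates of $\pi_qQ$ with respect to these points are positive. Thus $\pi_qQ\in\ri\pi_qG^1(z)$, and $Q\in G^1(z)$ by Lemma \ref{conv}(iii). This is \eqref{H} for $j=1$.

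Assume \eqref{H} for some $j\in\{1,2\}$. Let $z_0\in Z\cap V$, $Q\in H(z_0)$ and $k\ge q$. Since $Q\in G^1(z_0)$, some $k$-section $F$ of $G$ passes through $Q$ at $z_0$. For $z\in Z$ near $z_0$ we have $T^k_zF\in\pi_kA(z)$ and $\|T^q_zF-\pi_qP\|<\ve$. Therefore $T^k_zF\in\pi_kH(z)\subset\pi_kG^j(z)$. For $z\in U\setminus Z$ we have $G^j(z)=G(z)$. So $F$ is a $k$-section of $G^j$ near $z_0$. By Proposition \ref{loc}, $Q\in G^{j+1}(z_0)$.\bx

{\it Proof of Theorem \ref{TERM}.} For $\alpha\le\lambda$ put
$$
I_\alpha(x):=I(G^\alpha(x)),\qquad r_\alpha(x):=r(\sat I_\alpha(x)),
$$
and let $Z_\alpha$ be the closure of the set $\{x:G^{\alpha+1}(x)\ne G^\alpha(x)\}$. Off $Z_\alpha$ all later refinements coincide with $G^\alpha$. As $\alpha$ grows, the sets $Z_\alpha$ do not increase and the ordinals $r_\alpha(x)$ do not decrease.

We use the ordinal product $3\beta$. Thus $3(\beta+1)=3\beta+3$, and $3\beta=\beta$ if $\beta$ is a limit ordinal. Let us prove by induction that, whenever $3\beta\le\lambda$,
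\begin{equation}\label{ind}
r_{3\beta}(x)\ge\beta\quad\text{for all } x\in Z_{3\beta}.
\end{equation}
This is trivial for $\beta=0$, and for limit $\beta$ it follows from the monotonicity just noted.

Assume \eqref{ind}, put $\alpha:=3\beta$, and let $\alpha+3\le\lambda$. We must show that $r_{\alpha+3}(x)\le\beta$ implies $x\notin Z_{\alpha+3}$. Put $J:=\sat I_{\alpha+3}(x)$. By Lemma \ref{semi}, applied to $G^{\alpha+2}$, there is a punctured open ball $U$ about $x$ on which
$$
h_{\sat I_\alpha(y)}\le h_{I_\alpha(y)}\le h_{I_{\alpha+2}(y)}\le h_J .
$$
If $y\in U\cap Z_\alpha$, then $r_\alpha(y)\ge\beta\ge r(J)$. By Proposition \ref{RANK}(i) these four functions are then equal. Consequently
$$
\sat I_\alpha(y)=I_\alpha(y)=I_{\alpha+2}(y),\qquad y\in U\cap Z_\alpha,
$$
and Lemma \ref{key} applies to $G^\alpha$ with $Z=U\cap Z_\alpha$. It gives
\begin{equation}\label{same}
\overline{\pi_kG^{\alpha+3}(y)}=\overline{\pi_kG^{\alpha+2}(y)},\qquad y\in U,\ k\ge0 .
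\end{equation}

Now let $y\in U\cup\{x\}$ and $P\in G^{\alpha+3}(y)$. For every $k$, some $k$-section of $G^{\alpha+2}$ passes through $P$ at $y$. Near $y$ it is also a $k$-section of $G^{\alpha+3}$: at $y$ its jet is $\pi_kP$, and at the other points we use \eqref{same}. Hence $G^{\alpha+4}=G^{\alpha+3}$ on the ball $U\cup\{x\}$, so $x\notin Z_{\alpha+3}$. This proves \eqref{ind}.

Let $n\ge2$ and fix $k$. Take $\beta<\lambda$ from Proposition \ref{RANK}(ii) and put $\alpha:=3\beta$. Then $\alpha+1<\lambda$. If $y\notin Z_\alpha$, then $G^\lambda(y)=G^\alpha(y)$. If $y\in Z_\alpha$, then $\pi_kI_\alpha(y)=0$ by \eqref{ind}, so $\pi_kG^\alpha(y)$ is a single point. As $G^\lambda(y)\ne\emptyset$, in both cases
$$
\pi_kG^\lambda(y)=\pi_kG^\alpha(y).
$$
Thus $G^\lambda$ and $G^\alpha$ have the same $k$-sections. Every $P\in G^\lambda(x)$ belongs to $G^{\alpha+1}(x)$, so one of these sections passes through $P$ at $x$. Since $k$ is arbitrary, $G^\lambda$ is stable.

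Let $n=1$. By \eqref{ind} with $\beta=d$ and Proposition \ref{RANK}(iii), $G^{3d}(x)$ is a single point for $x\in Z_{3d}$. The values of $G^{3d+1}$ are non-empty, so $G^{3d+1}=G^{3d}$ everywhere.\bx

{\it Proof of Theorem \ref{MAIN}.} By \eqref{nec}, the Taylor series at $x$ of any smooth selection of $G$ belongs to $G^\lambda(x)$. Conversely, suppose that all the sets $G^\lambda(x)$ are non-empty. Then $G^\lambda$ is stable by Theorem \ref{TERM}. By Theorem \ref{STAB}, every element of $G^\lambda(x)$ is the Taylor series at $x$ of a smooth selection of $G^\lambda$, and hence of $G$.\bx

\section{Sharpness of the ordinal $\omega^{n-1}\cdot d$}

In this section $n\ge2$, and points of $\RN$ are written as $(s,y_1,\dots,y_{n-1})$. Arcs with growing order of contact occur in Paw{\l}ucki's example \cite{P}. We attach such arcs at a dense subset of a Cantor set, so that the same obstruction reappears after each refinement.

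Every ordinal $\gamma<\lambda$ has a unique expansion
$$
\gamma=\omega^{n-1}\gamma_0+\omega^{n-2}\gamma_1+\dots+\gamma_{n-1}
$$
with non-negative integers $\gamma_i$ and $\gamma_0<d$. The order of these ordinals is the lexicographic order of the vectors $(\gamma_i)$. Put
$$
Y_\gamma:=y_1^{\gamma_1}\cdots y_{n-1}^{\gamma_{n-1}}e_{\gamma_0},\qquad
|\gamma|:=\sum_{i=0}^{n-1}\gamma_i,\qquad w_j(\gamma):=\sum_{i=0}^{n-1}\gamma_i\,j^{\,n-i}.
$$
If $\gamma'>\gamma$ and $i$ is the first index at which they differ, then $w_j(\gamma')-w_j(\gamma)\ge j^{n-i}-|\gamma|j^{n-i-1}$. Hence
\begin{equation}\label{w}
w_j(\gamma')-w_j(\gamma)\ge j-|\gamma|>0\quad\text{for all }\gamma'>\gamma\text{ and } j>|\gamma| .
\end{equation}

Let $\Cc\subset[0,1]$ be the middle-third Cantor set. Enumerate its gaps as $(a_j,a_j+\ell_j)$, $j\ge1$. Consider the arcs
$$
\Sigma_j:=\sigma_j([0,\ell_j/2]),\qquad
\sigma_j(\tau):=\big(a_j+\tau,\ \tau^{j^{n-1}},\ \tau^{j^{n-2}},\dots,\tau^{j}\big).
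$$
They are disjoint and their diameters tend to $0$, so the set
$$
E:=(\Cc\times\{0\})\cup\bigcup_{j\ge1}\Sigma_j
$$
is compact. For a mapping $F=\sum F_ie_i$ put
$$
L_jF(\tau):=\sum_{i=0}^{d-1}\tau^{\,ij^n}F_i(\sigma_j(\tau)).
$$
Then $L_jY_\gamma=\tau^{w_j(\gamma)}$. Finally, let $c_j\in\{0,1\}$ be the parity of the step of Cantor's construction at which the $j$-th gap is removed. The sets $\{a_j:c_j=0\}$ and $\{a_j:c_j=1\}$ are dense in $\Cc$, and they remain dense after the removal of finitely many points.

\medskip
{\it Proof of Theorem \ref{SHARP}.} Fix $\beta$ with $1\le\beta<\lambda$, and consider the equations
\begin{equation}\label{eq}
F_0=0\ \text{ on }\Cc\times\{0\},\qquad
L_jF(\tau)=c_j\tau^{w_j(\beta)}\quad(j\ge1,\ 0<\tau\le\ell_j/2).
\end{equation}
They say that $F(x)$ lies in a certain hyperplane $K(x)$ for each $x\in E$. Let $G:=G_K$. We show that $G$ has no smooth selection, and that $G^\alpha$ has non-empty values for all $\alpha<\beta$. Since $\lambda$ is a limit ordinal, this proves the theorem.

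\medskip
{\it Step 1. There is no smooth selection.} Suppose that $F\in C^\infty$ satisfies \eqref{eq}. Let $u_\gamma(s)$ be the coefficient of $Y_\gamma$ in the Taylor series of $F(s,\cdot)$ at $y=0$. Let $\gamma\le\beta$, and assume that $u_{\gamma'}=0$ on $\Cc$ for all $\gamma'<\gamma$. Since $\Cc$ is perfect, all derivatives of these functions vanish on $\Cc$. So the Taylor series of $L_jF$ at $\tau=0$ is
$$
\sum_{\gamma'\ge\gamma}(T_{a_j}u_{\gamma'})(\tau)\,\tau^{w_j(\gamma')}=c_j\tau^{w_j(\beta)} .
$$
For $j>|\gamma|$ compare the coefficients of $\tau^{w_j(\gamma)}$, using \eqref{w}. If $\gamma<\beta$, we get $u_\gamma(a_j)=0$, and therefore $u_\gamma=0$ on $\Cc$. By transfinite induction our assumption holds for $\gamma=\beta$. The same comparison then gives $u_\beta(a_j)=c_j$ for $j>|\beta|$. This contradicts the continuity of $u_\beta$.

\medskip
{\it Step 2. The refinements are non-empty.} Off $E$ all refinements equal $\Fc$. For $1\le\mu\le\beta$ let $\Mc_\mu$ be the space of finite sums $\sum_{\gamma\ge\mu}q_\gamma(s)Y_\gamma$ with polynomial coefficients $q_\gamma$. For $x\in E$ define
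$$
H_\mu(x):=
\begin{cases}
\{T_xQ:\ Q\in\Mc_\mu,\ L_jQ\equiv c_j\tau^{w_j(\beta)}\}&\text{if } x\in\Sigma_j,\\
\{T_xQ:\ Q\in\Mc_\mu\}&\text{if $x$ lies on no arc.}
\end{cases}
$$
These sets decrease as $\mu$ grows. They are non-empty, since we may take $Q=c_jY_\beta$ or $Q=0$. It remains to prove that
\begin{equation}\label{low}
H_{\alpha+1}(x)\subset G^\alpha(x),\qquad x\in E,\ \ \alpha<\beta .
\end{equation}
For $\alpha=0$ this holds because the $e_0$-component of any $Q\in\Mc_1$ vanishes for $y=0$. For limit $\alpha$ it follows from the earlier cases by monotonicity.

Assume \eqref{low} for $\alpha$, and let $\mu:=\alpha+1<\beta$. Let $x\in E$, and let $Q\in\Mc_{\mu+1}$ be as in the definition of $H_{\mu+1}(x)$. Then $T_xQ\in G^\alpha(x)$. Given $k$, we construct a $k$-section of $G^\alpha$ passing through $T_xQ$ at $x$.

For $j>|\mu|$ put
$$
g_j(\tau):=\tau^{-w_j(\mu)}\big(c_j\tau^{w_j(\beta)}-L_jQ(\tau)\big).
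$$
By \eqref{w}, $g_j$ is a sum of at most $C$ terms $b\tau^v$ with $|b|\le C$ and $j-|\mu|\le v\le Cj^n$. Here and below $C$ does not depend on $j$. The polynomial mapping
$$
Q^{(j)}:=Q+g_j(s-a_j)Y_\mu
$$
belongs to $\Mc_\mu$ and satisfies $L_jQ^{(j)}\equiv c_j\tau^{w_j(\beta)}$.

Choose $j_0>|\mu|+k$ so large that $x\notin\Sigma_j$ for $j\ge j_0$. Let $\chi\in C^\infty(\R)$ equal $1$ on $(-\infty,2/3]$ and $0$ on $[3/4,\infty)$. For $j\ge j_0$ define
$$
\tilde g_j(s):=\chi\big((s-a_j)/\ell_j\big)\,g_j(s-a_j)\ \text{ for } s\ge a_j,\qquad
\tilde g_j(s):=0\ \text{ for } s<a_j .
$$
This is a $C^k$ function whose $k$-jet vanishes outside the $j$-th gap. Since $\ell_j\le1/3$, its derivatives of order at most $k$ are bounded by $Cj^{nk}3^{-(j-|\mu|-k)}$. Hence the series $g:=\sum_{j\ge j_0}\tilde g_j$ converges in $C^k(\R)$. Put
$$
F:=Q+g(s)Y_\mu .
$$

Let $U$ be an open neighborhood of $x$ which misses every arc $\Sigma_j$ with $j<j_0$ and $x\notin\Sigma_j$. Let $z\in U\cap E$. If $z\in\Sigma_j$ with $j\ge j_0$, then
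$$
T^k_zF=T^k_zQ^{(j)}\in\pi_kH_\mu(z).
$$
Indeed, $F=Q^{(j)}$ near $z$ unless $z=\sigma_j(0)$, and at $\sigma_j(0)$ both jets equal $T^k_zQ$. Any other $z\in U\cap E$ lies either on no arc or on the arc containing $x$. For such $z$, and in particular for $z=x$, we have $T^k_zF=T^k_zQ\in\pi_kH_\mu(z)$.

By the induction hypothesis, $F$ is a $k$-section of $G^\alpha$ on $U$. Since $k$ is arbitrary, Proposition \ref{loc} gives $T_xQ\in G^{\alpha+1}(x)$. This proves \eqref{low} and the theorem.\bx

\begin{remark}{\em
If $G_f^1$ has non-empty values, then $f$ has a $C^k$ extension for every finite $k$, by Proposition \ref{loc} and a partition of unity. So for $d=1$ the case $\alpha=1$ of Theorem \ref{SHARP} already contains the negative part of Theorem \ref{MP}.}
\end{remark}

\begin{remark}{\em
All $\lambda$ refinements may be needed for a single bundle. Take $c_j=0$ for all $j$ in \eqref{eq}, so that $G$ does not depend on $\beta$. Step 1 shows that every smooth selection has zero Taylor series at the origin, whence $G^\lambda(0)=\{0\}$ by Theorem \ref{MAIN}. The origin lies on no arc, so Step 2 shows that $G^\alpha(0)$ contains $T_0Y_{\alpha+1}\ne0$ for every $\alpha<\lambda$. For $d=1$ this means that exactly $\omega^{n-1}$ refinements are required to find the Taylor series of the $C^\infty$ functions which vanish on $E$.}
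\end{remark}

\end{document}
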